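\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}

\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Globalization without auxiliary ramification]{Globalization without auxiliary ramification and uniqueness of $\gamma$-factors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We remove the auxiliary places from the local-global principle for reductive groups in positive characteristic. Over any curve of large gonality, a discrete series representation is a local component of a cusp form of arbitrary prescribed level at the other places, subject to the obvious condition on its central character. For compactly induced generic supercuspidal representations of split groups with connected center, every hyperbolic curve will do. For any split group and any representation of its dual group, we show by the same methods that the global functional equation determines the local $\gamma$-factors up to a value of the central character. Multiplicativity is no longer assumed: it is a consequence.
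\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field of characteristic $p$, and let $G$ be a connected reductive group over $F$. A standard way to study a representation $\pi$ of $G(F)$ is to realize it as a local component of a cusp form whose other components are already understood. The construction of such forms by Poincar\'e series goes back to Henniart, Vign\'eras and Shahidi \cite{He,Vi,Sh}. Over a number field, the Archimedean places provide the room that the construction needs. Over a function field, one allows auxiliary ramification instead. Henniart and Lomel\'i \cite{HL} globalize a supercuspidal representation of ${\rm GL}_n(F)$ with two auxiliary tame places, and use this to characterize Rankin-Selberg $\gamma$-factors. Gan and Lomel\'i \cite{GLo} treat all reductive groups and the Langlands-Shahidi factors, again with tame principal series at auxiliary places. Further globalization theorems are due to Gan, Harris and Sawin \cite{GHS}; the appendix by Beuzart-Plessis reaches the discrete series through the simple trace formula. The auxiliary places are the reason why multiplicativity, usually the hardest local property to verify, is among the axioms of \cite{HL,GLo}.

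We show that they can be dispensed with. Theorem~\ref{ds} globalizes any discrete series representation, at any prescribed level away from the given place, over every curve of large enough gonality. There is no restriction on $p$, the group may be wildly ramified, and no construction of representations is used. For split groups with connected center and generic supercuspidal representations, Theorem~\ref{sc} produces globally generic cusp forms with prescribed components on a finite set $S$ and no other ramification. If the representations are compactly induced, the only condition on the curve is $2g-2+\deg S>0$, and this condition cannot be dropped. Our application is Theorem~\ref{unique}: for any split $G$ and any representation $r$ of its dual group, a system of $\gamma$-factors that varies algebraically and satisfies the global functional equation is the system of Genestier and Lafforgue \cite{GLa}, up to a value of the central character. The theorem of \cite{HL} concerns the case of ${\rm GL}_m\times{\rm GL}_n$ and the tensor product.

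The proof of Theorem~\ref{ds} does not use the trace formula, in contrast with Clozel's limit multiplicity theorem for number fields \cite{Cl}. It combines two ideas from the study of lattices. The first is Benjamini-Schramm convergence, obtained through invariant random subgroups \cite{ABB,GeLe}. We follow the strategy of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}, with the gonality in place of the degree of a number field. The second is L\"uck's integrality argument \cite{Lu}, whose extension to all eigenvalues is due to Thom \cite{Th}. Petersen, Sauer and Thom \cite{PST} used that argument for the Betti numbers of lattices in totally disconnected groups; we apply it to a presentation of an arbitrary square-integrable Hecke module.

Our results have definite limits. The bound on the gonality is not effective. In the sharp form of Theorem~\ref{sc} we assume compact induction, and without it we need large genus. We prove nothing in characteristic zero.

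\section{A uniqueness theorem}

\subsection{Notation} For a local field $F$ we write $\mathcal{O}_F$, $k_F$ and $q_F$ for its ring of integers, its residue field and the cardinality of the latter. We regard $k_F$ as a subfield of $F$. For a global function field $K$ we write $\A$ for its ad\`eles, $g$ for its genus, $k$ for its field of constants, and $q=|k|$. The \emph{gonality} of $K$ is the least degree of a non-constant element of $K$. The central character of a representation $\pi$ is $\omega_\pi$.

Except in Theorem~\ref{ds} and \S~5, $G$ is a split connected reductive group over $\mathbb{F}_p$, with center $Z$, Borel subgroup $B=TN$ and Weyl group $W$. We fix an algebraic representation $r$ of the dual group $\widehat{G}$, and let $z_r:\mathbb{G}_m\to Z$ be the cocharacter dual to $\det r$. For a Levi subgroup $M$, let $X(M)$ be the complex torus of unramified characters of $M(F)$.

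Let $\mathscr{L}(p)$ be the class of triples $(F,\pi,\psi)$, where $F$ is a local field of characteristic $p$, $\pi$ is an irreducible smooth representation of $G(F)$, and $\psi$ is a non-trivial character of $F$. When $Z$ is a torus, all non-degenerate characters of $N(F)$ are conjugate, and we also consider the subclass $\mathscr{L}^{\rm gen}(p)$ where $\pi$ is generic.

\subsection{Theorem.}\label{unique} \emph{Let $\gamma$ and $\gamma'$ be two rules that assign an element of $\mathbb{C}(q_F^{-s})^\times$ to each triple in $\mathscr{L}(p)$, and that both have the following properties.}
\begin{itemize}
\item[(i)] (Naturality). \emph{The factor $\gamma(s,\pi,r,\psi)$ is invariant under isomorphisms of local fields and of representations.}
\item[(ii)] (Dependence on $\psi$). \emph{For $a\in F^\times$ and $\psi^a(x)=\psi(ax)$,
\begin{equation*}
\gamma(s,\pi,r,\psi^a)=\omega_\pi(z_r(a))\,|a|_F^{(s-\frac12)\dim r}\,\gamma(s,\pi,r,\psi).
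\end{equation*}}
\item[(iii)] (Algebraic variation). \emph{Given $F$, $\psi$ and a supercuspidal representation $\sigma$ of a Levi subgroup $M(F)$, there are $P,Q\in\mathbb{C}[X(M)][q_F^{\pm s}]$ with the following property. If $\pi$ is a subquotient of the representation parabolically induced from $\sigma\otimes\chi$, then $P(\chi)$ and $Q(\chi)$ are non-zero and $\gamma(s,\pi,r,\psi)=P(\chi)/Q(\chi)$.}
\item[(iv)] (Global functional equation). \emph{Let $K$ be a global field of characteristic $p$, $\Psi$ a non-trivial character of $K\backslash\A$, and $\Pi$ a cuspidal automorphic representation of $G(\A)$. If $\Pi$ and $\Psi$ are unramified outside the finite set $S$, then
\begin{equation*}
L^S(s,\Pi,r)=\prod_{v\in S}\gamma(s,\Pi_v,r,\Psi_v)\,L^S(1-s,\Pi,\widetilde{r}).
\end{equation*}}
\end{itemize}
\emph{Then for each $F$ there is an element $z_F\in Z(k_F)$ such that, for all $\pi$ and $\psi$,
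\begin{equation*}
\gamma(s,\pi,r,\psi)=\omega_\pi(z_F)\,\gamma'(s,\pi,r,\psi).
\end{equation*}
If $Z$ is a torus, the same holds for rules defined only on $\mathscr{L}^{\rm gen}(p)$, with {\rm (iii)} required only for generic $\pi$ and {\rm (iv)} only for globally generic $\Pi$.}

\medskip

The proof is in \S~3. We first discuss existence and draw a consequence.

\subsection{Remark.} The ambiguity does occur: for $z\in Z(\mathbb{F}_p)$, multiplying a rule by $\omega_\pi(z)$ preserves (i)--(iv). The signs $\omega(-1)$ by which normalizations of Rankin-Selberg factors differ are of this kind.

\subsection{Existence} Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb{Q}}_\ell\simeq\mathbb{C}$. Genestier and Lafforgue \cite{GLa} attach to $\pi$ a semisimple parameter $\varphi_\pi$. It is natural in $F$, and is compatible with central characters, twists, parabolic induction and, up to semisimplification, the global parameters of \cite{La}; see also \cite[\S~1]{GHS}. Hence the Galois factor $\gamma(s,r\circ\varphi_\pi,\psi)$ satisfies (i)--(iii). It satisfies (iv) by Grothendieck's functional equation and the product formula \cite{De,Lau}, since a local $\gamma$-factor depends only on the semisimplification.

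\subsection*{Corollary.} \emph{Let $\gamma$ be a rule as in Theorem~\ref{unique}. Then
\begin{equation*}
\gamma(s,\pi,r,\psi)=\omega_\pi(z_F)\,\gamma(s,r\circ\varphi_\pi,\psi).
\end{equation*}
We have $z_F=1$ if $G$ is adjoint, or if $\gamma$ is the usual product of Tate factors on the tamely ramified principal series.}

\medskip

Indeed, every character of $Z(k_F)$ occurs in a tamely ramified principal series. Thus, once normalized, $\gamma$ inherits multiplicativity, the local functional equation and stability under highly ramified twists from the Galois factors.

\section{Proof of Theorem~\ref{unique}}

The proof rests on the first of three local-global results, which we state in this section and prove in \S\S~4--6. For a Bernstein component $\Omega$ of $G(F)$, let $\mathfrak{Z}_\Omega$ be its ring of regular functions, which is a factor of the Bernstein center \cite{Be}. The group $Z(k_F)$ acts on all representations in $\Omega$ by one character $\chi_\Omega$.

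\subsection{Proposition.}\label{dense} \emph{Let $F=k((t))$. Let $\Omega_0,\dots,\Omega_d$ be Bernstein components of $G(F)$, with $\Omega_0$ supercuspidal and $\prod_i\chi_{\Omega_i}=1$. Consider all function fields $K$ with field of constants $k$, all choices of distinct rational places $v_0,\dots,v_d$ with $k$-isomorphisms $K_{v_i}\simeq F$, and all cuspidal representations $\Pi$ of $G(\A)$ that are unramified outside the $v_i$ and have $\Pi_{v_i}$ in $\Omega_i$. Then the tuples $(\Pi_{v_0},\dots,\Pi_{v_d})$ have Zariski dense image in $\prod_i\Omega_i$. If $Z$ is a torus and each $\Omega_i$ contains a generic representation, the globally generic $\Pi$ suffice.}

\subsection{}\label{ratio} Put $\kappa=\gamma/\gamma'$. By (ii) it does not depend on $\psi$, so we write it as $\kappa(\pi)$. By (iv), $\prod_{v\in S}\kappa(\Pi_v)=1$. If $\Pi$ is unramified at a place $u$, we may choose $\Psi$ unramified at $u$, take $S$ not containing $u$, and compare $S$ with $S\cup\{u\}$. This gives $\kappa(\Pi_u)=1$. Therefore
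\begin{equation}\label{product}
\prod_{v\in S}\kappa(\Pi_v)=1\quad\text{whenever $\Pi$ is unramified outside $S$.}
\end{equation}

Fix $F$; by (i) we may take $F=k((t))$. A component $\Omega$ is the quotient of some $X(M)$ by a finite group, and the ratio $P/Q$ in (iii) is invariant under this group. (In the generic case we only consider components containing a generic representation. Every point of such a component is the cuspidal support of a generic representation.) Multiplying $P$ and $Q$ by the other conjugates of $Q$, we may assume that they have coefficients in $\mathfrak{Z}_\Omega$. So on $\Omega$ we have $\kappa=P_\Omega/Q_\Omega$, where $P_\Omega,Q_\Omega\in\mathfrak{Z}_\Omega[q^{\pm s}]$ are non-zero at every point.

For components as in the proposition, \eqref{product} shows that the coefficients of $\prod P_{\Omega_i}-\prod Q_{\Omega_i}$ vanish on a Zariski dense set. Hence
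\begin{equation}\label{relation}
\kappa(\pi_0)\cdots\kappa(\pi_d)=1
\end{equation}
whenever $\pi_0$ is supercuspidal and $\prod\omega_{\pi_i}$ is trivial on $Z(k)$.

Choose a generic supercuspidal $\pi_0$, for instance a simple supercuspidal representation \cite{GR}. Every character of $Z(k)$ occurs in a generic subquotient of a principal series, so we can choose $\pi_1$ with $\omega_{\pi_0}\omega_{\pi_1}$ trivial on $Z(k)$. Then $\kappa(\pi_0)\kappa(\pi_1)=1$. Adjoining this pair to any tuple, we see that \eqref{relation} holds without the supercuspidality assumption. With two factors, it says that $\kappa(\pi)$ depends only on $\omega_\pi|_{Z(k)}$. With three, it says that $\kappa$ is a homomorphism from the character group of $Z(k)$ to $\mathbb{C}(q^{-s})^\times$. Such a homomorphism is evaluation at an element of $Z(k)$. \qed

\medskip

For the discrete series we can do better than Zariski density.

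\subsection{Theorem.}\label{sc} \emph{Assume that $Z$ is a torus. Let $K$ be a global function field of genus $g$, and $S$ a finite non-empty set of places. For $v\in S$, let $\pi_v$ be a unitary generic supercuspidal representation of $G(K_v)$. Assume that $\prod_{v\in S}\omega_{\pi_v}$ is trivial on $Z(\mathcal{O}_S)$, where $\mathcal{O}_S$ is the ring of $S$-integers. Assume also that either}
\begin{itemize}
\item[(a)] \emph{each $\pi_v$ is compactly induced from an open subgroup that contains the center and is compact modulo the center, and $2g-2+\deg S>0$; or}
\item[(b)] \emph{$g$ exceeds a bound that depends only on the pairs $(K_v,\pi_v)$.}
\end{itemize}
\emph{Then there is a globally generic cuspidal representation $\Pi$ of $G(\A)$, unramified outside $S$, such that $\Pi_v\simeq\pi_v$ for all $v\in S$.}

\subsection{Theorem.}\label{ds} \emph{Let $G$ be a connected reductive group over a local field $F$ of characteristic $p$, whose adjoint group has no anisotropic $F$-simple factor. Let $\pi$ be a discrete series representation of $G(F)$, and let $0<\epsilon<1$. There is an integer $n_0$ with the following property.}

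\emph{Let $K$ be a function field of gonality at least $n_0$, with a place $v$ and an isomorphism $K_v\simeq F$. Let $\mathbf{G}$ be a reductive group over $K$, with center $\mathbf{Z}$, such that $\mathbf{G}\times_KF\simeq G$ and every $F$-rational character of $G$ is defined over $K$. Let $U$ be any compact open subgroup of $\mathbf{G}(\A^v)$. Then the following are equivalent:}
\begin{itemize}
\item[(i)] \emph{there is a cuspidal representation $\Pi$ of $\mathbf{G}(\A)$ with $\Pi_v\simeq\pi$ and $\Pi^U\neq0$;}
\item[(ii)] \emph{$\omega_\pi$ is trivial on $\mathbf{Z}(K)\cap U$.}
\end{itemize}
\emph{If $G$ is adjoint, the multiplicity of $\pi$ in the space of $U$-invariant cusp forms is at least $(1-\epsilon)\,d(\pi)\,{\rm vol}(\mathbf{G}(K)\backslash\mathbf{G}(\A))$. Here $d(\pi)$ is the formal degree and $U$ has volume $1$.}

\subsection{Remark.} Compact induction is known for ${\rm GL}_n$ \cite{BK}, and whenever $p$ does not divide $|W|$ \cite{Fi}. In these cases, Theorem~\ref{sc} applies to every curve of positive genus. The inequality in (a) cannot be dropped. Take $G={\rm PGL}_2$, $K=k(t)$ and $S=\{\infty\}$. By the Langlands correspondence for ${\rm GL}_2$, a globalization of a depth zero supercuspidal representation would give a local system on the affine line whose ramification at infinity is tame and non-trivial. There is no such local system.

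\subsection{Remark.} In Theorem~\ref{ds}, take $\mathbf{G}$ split, $v$ rational and $U=\prod_{u\neq v}G(\mathcal{O}_u)$. We find that, in large gonality, $\pi$ has a globalization unramified at all other places exactly when $\omega_\pi$ is trivial on $Z(k)$. By \eqref{product}, a rule on $\mathscr{L}(p)$ is determined on these representations by (i), (ii) and (iv) of Theorem~\ref{unique} alone.

\section{Proof of Theorem~\ref{sc}}

We compute a Whittaker coefficient of a Poincar\'e series, as in \cite{Vi,Sh,GLo}. The terms outside the Borel subgroup are usually removed by shrinking the support at auxiliary places. Here the degree of the canonical divisor removes them.

\subsection{}\label{setup} Let $\Psi$ be a non-trivial character of $K\backslash\A$. Put $\theta(n)=\Psi(\sum_\alpha x_\alpha(n))$, where the $x_\alpha$ are the coordinates of $N$ along the simple roots. Choose an id\`ele $a$ such that each character $\Psi_u(a_u\,\cdot)$ has conductor $\mathcal{O}_u$. Then $|a|_\A=q^{2g-2}$. At the places of $S$, we may prescribe these characters of conductor $\mathcal{O}_u$ in advance. Since $Z$ is a torus, there is $\tau\in T(\A)$ with $\alpha(\tau)=a$ for all simple $\alpha$. We write $\theta^\tau(n)=\theta(\tau n\tau^{-1})$. Its local components $\theta^\tau_u$ are trivial on $N(\mathcal{O}_u)$.

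Let $\lambda$ be the sum of the positive roots. Let $e$ be a highest weight vector in the irreducible representation of $G/Z$ over $\mathbb{F}_p$ of highest weight $\lambda$. For $w\in W$, with representative $\dot w\in G(\mathbb{F}_p)$, define $\Delta_w(y)$ by the condition that the component of $ye$ of weight $w\lambda$ is $\Delta_w(y)\,\dot we$. This regular function is invariant under $Z$, and $|\Delta_w|_u\leq1$ on $Z(K_u)G(\mathcal{O}_u)$. The weight $\lambda-w\lambda$ is a sum of $h(w)$ simple roots, with $h(w)>0$ if $w\neq1$.

Let $\gamma\in N(K)\dot w\delta N(K)$ with $\delta\in T(K)$, and let $n_1,n_2\in N(\A)$. The group $N$ fixes $e$, and it changes $\dot we$ only by vectors of higher weight. Hence $\Delta_w(\tau^{-1}n_1\gamma n_2\tau)=\lambda(\delta)\,(\lambda-w\lambda)(\tau)$. The product formula gives
\begin{equation}\label{minor}
|\Delta_w(\tau^{-1}n_1\gamma n_2\tau)|_\A=q^{(2g-2)h(w)}.
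\end{equation}

\subsection{Lemma.}\label{kuz} \emph{Let $Z'$ be either $Z$ or the trivial group. Let $f$ be a smooth function on $G(\A)$ that transforms by a character of $Z'(K)\backslash Z'(\A)$ and has compact support modulo $Z'(\A)$. Assume that}
\begin{equation}\label{small}
|\Delta_w(y)|_\A<q^{(2g-2)h(w)}\qquad(w\neq1,\ y\in{\rm supp}\,f).
\end{equation}
\emph{Put ${\rm P}f(x,y)=\sum_{\gamma\in Z'(K)\backslash G(K)}f(x^{-1}\gamma y)$. Then, for some $c>0$,}
\begin{multline*}
\iint_{(N(K)\backslash N(\A))^2}{\rm P}f(n_1\tau,n_2\tau)\,\theta(n_1)\overline{\theta(n_2)}\,dn_1\,dn_2\\
=c\sum_{z\in Z'(K)\backslash Z(K)}\int_{N(\A)}f(zn)\overline{\theta^\tau(n)}\,dn.
\end{multline*}

\noindent\emph{Proof.} By \eqref{minor} and \eqref{small}, only $\gamma\in B(K)$ contribute. Unfolding the sum over $N(K)$, we find that $\delta\in Z'(K)\backslash T(K)$ contributes
\begin{equation*}
\int_{N(K)\backslash N(\A)}\theta(n_1)\overline{\theta(\delta^{-1}n_1\delta)}\,dn_1\int_{N(\A)}f(\delta\tau^{-1}n\tau)\overline{\theta(n)}\,dn.
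\end{equation*}
The first integral vanishes unless $\alpha(\delta)=1$ for all simple $\alpha$, that is, unless $\delta\in Z(K)$. A change of variables in the second gives the formula. \qed

\subsection{} We now choose a coefficient $f_v$ of $\pi_v$, or a finite sum of coefficients, with
\begin{equation}\label{nonzero}
\int_{N(K_v)}f_v(n)\overline{\theta^\tau_v(n)}\,dn\neq0.
\end{equation}
This is possible because $\pi_v$ is generic and supercuspidal, so that it is a direct summand of the representation compactly induced from $\omega_{\pi_v}\theta_v^\tau$. In case (b), any such choice will do. The functions $|\Delta_w|_v$ are bounded on the support of $f_v$, by a constant that depends only on $(K_v,\pi_v)$.

In case (a), we claim that $f_v$ can be chosen so that in addition
\begin{equation}\label{sharp}
|\Delta_w(y)|_v\leq q_v^{-h(w)}\qquad(y\in{\rm supp}\,f_v).
\end{equation}
Let $\pi_v$ be compactly induced from $(J,\rho)$. By genericity and Mackey's formula, we may conjugate this pair so that $\rho$ contains a unit vector $\xi$ on which $J\cap N(K_v)$ acts by $\theta_v^\tau$. The group $J$ fixes the barycenter $x$ of a facet in the building of $G/Z$. The building is covered by the $N(K_v)$-translates of the apartment of $T$. After a further conjugation by $N(K_v)$, we may therefore assume that $x$ lies in that apartment. We take the origin to be the point fixed by $G(\mathcal{O}_v)$, and choose signs so that the stabilizer of $x$ meets the root group of $\alpha$ in $\{b:|b|_v\leq q_v^{\alpha(x)}\}$.

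Let $f_v(y)=\langle\rho(y)\xi,\xi\rangle$ for $y\in J$, and $f_v=0$ outside $J$. This is a coefficient of $\pi_v$, and it satisfies \eqref{nonzero}. Suppose that $\alpha(x)<1$ for some simple root $\alpha$. Let $N^\alpha$ be the unipotent radical of the corresponding maximal parabolic subgroup. Then $\theta_v^\tau$ is trivial on $J\cap N^\alpha(K_v)$, so the integral of $f_v$ over $N^\alpha(K_v)$ is non-zero. This contradicts supercuspidality. Thus $\alpha(x)\geq1$ for all simple $\alpha$.

Over a suitable finite extension $F'$ of $K_v$, the point $x$ is the translate of the origin by an element $t_x\in(T/Z)(F')$ with $|\alpha(t_x)|_v=q_v^{\alpha(x)}$. The image of $J$ then lies in $t_x\,(G/Z)(\mathcal{O}_{F'})\,t_x^{-1}$. Hence $|\Delta_w|_v\leq q_v^{-(\lambda-w\lambda)(x)}$ on $J$, which proves \eqref{sharp}.

\subsection{} By the hypothesis on $Z(\mathcal{O}_S)$, the character $\prod_{v\in S}\omega_{\pi_v}$ extends to a unitary character $\omega$ of $Z(K)\backslash Z(\A)$ that is unramified outside $S$. For $u\notin S$, let $f_u$ be supported on $Z(K_u)G(\mathcal{O}_u)$, with $f_u(zy)=\omega_u(z)$ for $y\in G(\mathcal{O}_u)$. Put $f=\otimes f_u$.

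In case (a), the left side of \eqref{small} is at most $q^{-h(w)\deg S}$, so \eqref{small} holds. In case (b) it holds for large $g$. Apply Lemma~\ref{kuz} with $Z'=Z$. By \eqref{nonzero}, there is an $x$ such that the function $\phi={\rm P}f(x,\cdot)$ has a non-zero Whittaker coefficient.

The function $\phi$ is compactly supported modulo $G(K)Z(\A)$. It is cuspidal because $f_v$ is a supercusp form for $v\in S$. It is fixed by $G(\mathcal{O}_u)$ for $u\notin S$, and it is $\pi_v$-isotypic for $v\in S$. Its projection to some irreducible cuspidal representation $\Pi$ has a non-zero Whittaker coefficient, and this $\Pi$ has the required properties. \qed

\section{Proof of Theorem~\ref{ds}}

In this section $G$ is as in Theorem~\ref{ds}, with center $Z$. As $Z$ is of multiplicative type, the torsion subgroup of $Z(F)$ is finite and of order prime to $p$. We write $\Gamma^x=x^{-1}\Gamma x$. We use reduction theory, and the basic properties of cusp forms over function fields, as in \cite{Ha,MW}.

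\subsection{Lemma.}\label{bs} \emph{Let $\cG=G(F)^m$ and $\cZ=Z(F)^m$. Let $\Gamma_n$ be discrete subgroups of $\cG$ such that $\Gamma_n\cZ$ is closed and of finite covolume. Let $C_n$ be the torsion subgroup of $\Gamma_n\cap\cZ$. Assume that there is an integer $e\geq1$ with the following property:}
\begin{itemize}
\item[$(*)$] \emph{for every compact $\mathcal{B}\subset\cG$ and all large $n$, every $\gamma\in\Gamma_n$ that has a conjugate in $\mathcal{B}$ satisfies $\gamma^e=1$.}
\end{itemize}
\emph{Then, for every compact set $\mathcal{B}$ and every open subgroup $J$, the proportion of $x\in\Gamma_n\cZ\backslash\cG$ such that $\Gamma_n^x\cap\mathcal{B}\subset C_nJ$ tends to $1$.}

\medskip

\noindent\emph{Proof.} The closed subgroups of $\cG$ form a compact metrizable space in the Chabauty topology. Let $\nu_n$ be the distribution of $\Gamma_n^x$, and let $\nu$ be any weak limit point of the $\nu_n$. It is a probability measure invariant under conjugation.

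Let $H$ be in the support of $\nu$. Every element of $H$ is a limit of conjugates of elements of $\Gamma_n$, with $n\to\infty$. By $(*)$, $H$ has exponent dividing $e$. A linear torsion group is locally finite, so $H$ is amenable. Bader, Duchesne and L\'ecureux \cite{BDL} prove that, in a second countable locally compact group, an invariant random subgroup that is almost surely amenable is almost surely contained in the amenable radical.

The amenable radical of $\cG$ is $\cZ$. Indeed, by Tits' simplicity theorem \cite{Ti}, a non-central normal subgroup contains the group generated by the root subgroups of some isotropic simple factor, and that group contains a discrete non-abelian free group. So $\nu$-almost every $H$ lies in the finite group $\cZ[e]$ of central elements killed by $e$.

We may assume that $J$ is a pro-$p$ group. The subgroups that avoid the compact set $\mathcal{B}\smallsetminus\cZ[e]J$ form an open set, which has measure $1$ for every limit point $\nu$. Its $\nu_n$-measure therefore tends to $1$. Finally, let $n$ be large and let $\gamma=zj\in\Gamma_n^x\cap\mathcal{B}$, with $z\in\cZ[e]$ and $j\in J$. Then $j^e=1$, so the order of $j$ is a power of $p$, while the order of $z$ is prime to $p$. Hence $z$ is a power of $\gamma$, and $z\in C_n$. \qed

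\medskip

The next lemma is the form of the arguments of \cite{Lu,Th} that we need.

\subsection{Lemma.}\label{atoms} \emph{Let $E\subset\mathbb{C}$ be a number field and let $R\geq1$. Let $P_n\in\mathcal{O}_E[X]$ be non-constant monic polynomials with real roots, such that all roots of $Q_n=N_{E/\mathbb{Q}}P_n$ have absolute value at most $R$. Let $\mu_n$ be the uniform probability measure on the roots of $P_n$, counted with multiplicity. Assume that $\mu_n\to\mu$ weakly and that $\mu(\{\beta\})=c>0$. Then $\beta$ is algebraic, and $\liminf\mu_n(\{\beta\})\geq c$.}

\medskip

\noindent\emph{Proof.} Let $l=[E:\mathbb{Q}]$, and list the roots $\beta_i$ of $Q_n$ with multiplicity. The product of the non-zero differences $\beta_i-\beta_j$ is a non-zero rational integer, and each factor has absolute value at most $2R$. For $0<\delta<1$, it follows that
\begin{equation*}
(\mu_n\times\mu_n)\{(x,y):0<|x-y|\leq\delta\}\leq\eta(\delta):=\frac{l^2\log 2R}{\log(1/\delta)}.
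\end{equation*}
Let $I$ be the open interval of length $\delta$ centered at $\beta$, with $\delta$ small. For large $n$ we have $\mu_n(I)\geq c-\delta$. Let $b_n$ be a point of $I$ of largest $\mu_n$-mass. Then $\mu_n(I)^2\leq\eta(\delta)+\mu_n(\{b_n\})\mu_n(I)$, so
\begin{equation}\label{mass}
\mu_n(\{b_n\})\geq c-\delta-\frac{\eta(\delta)}{c-\delta}\geq\frac c2.
\end{equation}
Every conjugate of $b_n$ is thus a root of $Q_n$ of multiplicity at least $\frac c2\deg P_n$. So $b_n$ is an algebraic integer of degree at most $2l/c$, with conjugates bounded by $R$. These numbers form a finite set, independent of $\delta$. For small $\delta$, this forces $b_n=\beta$. Now let $\delta\to0$ in \eqref{mass}. \qed

\subsection{} We turn to the theorem. It is clear that (i) implies (ii), so we assume (ii). Put $\cG=G(F)$, and let $\cG^1$ be the common kernel of its unramified characters. Let $\Lambda$ be the group of values, at a uniformizer, of the cocharacters of the maximal split central torus. Then $\Lambda\times\cG^1$ has finite index in $\cG$. By the hypothesis on characters, every unramified character of $\cG$ extends to an automorphic character that is trivial on $U$. We may therefore twist $\pi$ and assume that $\Lambda$ acts trivially.

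Let $\Gamma=\mathbf{G}(K)\cap U$, viewed in $\cG$. By the product formula and reduction theory, it is a lattice in $\cG^1$. The group $C=\mathbf{Z}(K)\cap U$ is finite, because $Z(F)\cap\cG^1$ is compact. Put
\begin{equation*}
\overline{\cG}=\cG/\Lambda C,\qquad\overline{\Gamma}=\Gamma/C.
\end{equation*}
Then $\overline{\Gamma}$ is a lattice in $\overline{\cG}$, and $\pi$ is a square-integrable representation of $\overline{\cG}$. We shall prove that, if the gonality is large enough,
\begin{equation}\label{goal}
\dim{\rm Hom}_{\overline{\cG}}\big(\pi,C_c^\infty(\overline{\Gamma}\backslash\overline{\cG})\big)\geq(1-\epsilon)\,d(\pi)\,{\rm vol}(\overline{\Gamma}\backslash\overline{\cG}).
\end{equation}

Suppose that \eqref{goal} fails for a sequence of data $(K_n,v_n,\mathbf{G}_n,U_n)$ whose gonality tends to infinity. Passing to a subsequence, we may assume that $C\subset Z(F)$ does not depend on $n$.

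The groups $\Gamma_n$ satisfy $(*)$. To see this, let $\gamma\in\Gamma_n$ have a conjugate in a fixed compact set. The coefficients of the characteristic polynomial of ${\rm Ad}(\gamma)$ lie in $K_n$. They are integral outside $v_n$ and bounded at $v_n$, so they have bounded degree. For large $n$ they are therefore constant, and lie in $k_F$. Hence ${\rm Ad}(\gamma)^{e_1}=1$, with $e_1$ depending only on $q_F$ and $\dim G$. Then $\gamma^{e_1}\in C$, and we take $e=e_1|C|$.

\subsection{}\label{finite} Fix a compact open subgroup $J$ of $\overline{\cG}$, the image of one in $\cG$, with $\pi^J\neq0$. Normalize the Haar measure so that $J$ has volume $1$. Let $\mathcal{B}\ni1$ be a compact, symmetric, $J$-bi-invariant generating set of $\overline{\cG}$, and let $Y_n=\overline{\Gamma}_n\backslash\overline{\cG}/J$. The point of $Y_n$ represented by $x$ has volume $|\overline{\Gamma}{}_n^x\cap J|^{-1}$. We call it \emph{$m$-good} if
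\begin{equation*}
\overline{\Gamma}{}_n^x\cap\mathcal{B}^{2m}\subset J_m:=\bigcap_{y\in\mathcal{B}^m}yJy^{-1}.
\end{equation*}
For such a point, the map $y\mapsto xy$ from $\mathcal{B}^m/J$ to $Y_n$ is injective. Moreover, all points in its image have the same volume, since $\overline{\Gamma}{}_n^x\cap yJy^{-1}=\overline{\Gamma}{}_n^x\cap J_m$ for $y\in\mathcal{B}^m$.

The map $\cG^1\to\overline{\cG}$ is proper. By Lemma~\ref{bs}, we can therefore choose $m_n\to\infty$ and positive numbers $\eta_n\to0$ such that the points which are not $m_n$-good carry at most a fraction $\eta_n^2$ of the volume of $Y_n$.

Partition $Y_n$ into classes of points of equal volume. Each class is finite. Discard the classes in which the proportion of points that are not $m_n$-good exceeds $\eta_n$; together they carry at most a fraction $\eta_n$ of the volume. A suitable finite union $A_n$ of the remaining classes then has the following properties:
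\begin{itemize}
\item[(1)] $|A_n|\geq{\rm vol}(A_n)\geq(1-2\eta_n)\,{\rm vol}(Y_n)$;
\item[(2)] at least $(1-\eta_n)|A_n|$ points of $A_n$ are $m_n$-good;
\item[(3)] if $x$ represents such a point, the image of $x\mathcal{B}^{m_n}$ lies in $A_n$.
\end{itemize}

\subsection{}\label{spectral} Let $\mathcal{H}$ be the Hecke algebra of $(\overline{\cG},J)$, with involution $a^*(y)=\overline{a(y^{-1})}$. Let $\mathcal{H}_0$ be the subalgebra of functions with values in $\overline{\mathbb{Q}}$. Let $D=D^*\in\mathcal{H}_0$. It acts by right convolution on $L^2(Y_n)$. We write $D_n$ for its compression to the space of functions supported on $A_n$. This is a self-adjoint operator, so it is diagonalizable with real eigenvalues.

We claim that \emph{every eigenvalue $\beta$ of $D$ on $\pi^J$ is algebraic, and satisfies}
\begin{equation}\label{kernel}
\liminf_{n\to\infty}\frac{\dim\ker(D_n-\beta)}{|A_n|}\geq d(\pi).
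\end{equation}

After scaling, we may assume that $D$ has values in the ring of integers of a number field $E$. The matrix of $D_n$ then has entries in $\mathcal{O}_E$. For each embedding $\iota$ of $E$ in $\mathbb{C}$, the absolute row sums of $\iota(D_n)$ are at most $\sum_{y\in\overline{\cG}/J}|\iota D(y)|$. This bounds the eigenvalues of all conjugates of $D_n$, uniformly in $n$.

Fix $j\geq0$. For large $n$, the diagonal entry of $D_n^j$ at an $m_n$-good point is the value at $1$ of the convolution power $D^j$, by (3) and the injectivity noted in \S~\ref{finite}. By (2), the normalized eigenvalue measures of $D_n$ therefore converge to the spectral measure $\mu$ of $D$ on $L^2(\overline{\cG})$ at the vector $\mathbf{1}_J$.

Let $\xi\in\pi^J$ be a unit eigenvector for $\beta$. The coefficient $y\mapsto\langle\pi(y)\xi,\xi\rangle$ is an eigenvector of $D$ in $L^2(\overline{\cG})$, with the same eigenvalue. Its squared norm is $d(\pi)^{-1}$, and its inner product with $\mathbf{1}_J$ is $1$. So $\mu(\{\beta\})\geq d(\pi)$, and Lemma~\ref{atoms} proves the claim.

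\subsection{} The self-adjoint elements span $\mathcal{H}_0$, so the claim shows that $\mathcal{H}_0$ has algebraic traces on the simple module $\pi^J$. The image of $\mathcal{H}_0$ spans ${\rm End}(\pi^J)$ over $\mathbb{C}$, and the trace form on it has values in $\overline{\mathbb{Q}}$. This image is therefore a $\overline{\mathbb{Q}}$-form of ${\rm End}(\pi^J)$, and $\pi^J$ is defined over $\overline{\mathbb{Q}}$.

Let $\xi\neq0$ be a vector in a $\overline{\mathbb{Q}}$-form of $\pi^J$. The algebra $\mathcal{H}$ is Noetherian \cite{Be}, so the annihilator of $\xi$ is generated as a left ideal by finitely many elements $a_i\in\mathcal{H}_0$. Take
\begin{equation*}
D=\sum_ia_i^*a_i,\qquad\beta=0.
\end{equation*}
Let $\phi\neq0$ be in $\ker D_n$, and extend it by zero to $Y_n$. Then
\begin{equation*}
\sum_i\|a_i\phi\|^2=\langle D\phi,\phi\rangle=\langle D_n\phi,\phi\rangle=0.
\end{equation*}
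So $a_i\phi=0$ on all of $Y_n$, and $\xi\mapsto\phi$ defines an isomorphism $\pi^J\simeq\mathcal{H}\phi$.

Let $V\subset C_c^\infty(\overline{\Gamma}_n\backslash\overline{\cG})$ be the representation generated by $\phi$. A proper subrepresentation of $V$ has no non-zero $J$-fixed vector, because $V^J=\mathcal{H}\phi$ is simple and generates $V$. It is therefore orthogonal to $V^J$, hence to $V$, and so it is zero. Thus $V\simeq\pi$, and $\phi$ is the image of $\xi$ under an intertwining map. The left side of \eqref{goal} is consequently at least $\dim\ker D_n$. By \eqref{kernel} and (1), \eqref{goal} holds for large $n$. This contradiction proves \eqref{goal}.

\subsection{} It remains to see that the functions just obtained are cuspidal. Let $V\simeq\pi$ be a subrepresentation of $C_c^\infty(\overline{\Gamma}\backslash\overline{\cG})$. Extending by zero, we regard its elements as compactly supported, $U$-invariant functions on $\mathbf{G}(K)\Lambda\backslash\mathbf{G}(\A)$.

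Let $\mathbf{P}=\mathbf{M}\mathbf{N}$ be a proper parabolic subgroup over $K$. Choose $a$ central in $\mathbf{M}(F)$ with $\delta_{\mathbf{P}}(a)>1$. Fix $\phi\in V$, an element $y\in\mathbf{G}(\A)$, and a compact open subgroup $U'$ of $\mathbf{G}(\A)$. For $x\in\mathbf{N}(\A)a^my$ we have
\begin{equation*}
|\mathbf{G}(K)\cap xU'x^{-1}|\geq\frac{{\rm vol}(\mathbf{N}(\A)\cap xU'x^{-1})}{{\rm vol}(\mathbf{N}(K)\backslash\mathbf{N}(\A))}=c\,\delta_{\mathbf{P}}(a)^m,
\end{equation*}
with $c>0$ independent of $m$ and $x$. The left side is bounded on the support of $\phi$. So the constant term $\phi_{\mathbf{P}}(a^my)$ vanishes for large $m$.

On the other hand, $\phi'\mapsto\phi'_{\mathbf{P}}(y^v)$ factors through the Jacquet module of $V$, on which $a$ acts invertibly and locally finitely. The sequence $(\phi_{\mathbf{P}}(a^my))_{m\in\mathbb{Z}}$ thus satisfies a linear recurrence that can be run in both directions. It therefore vanishes identically, and $\phi$ is cuspidal.

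The cusp forms on $\mathbf{G}(K)\Lambda\backslash\mathbf{G}(\A)$ form a direct sum of irreducible representations, so \eqref{goal} gives (i). For the last assertion of the theorem, apply \eqref{goal} to the groups $yUy^{-1}$, with $y\in\mathbf{G}(K)\backslash\mathbf{G}(\A^v)/U$, and add the results. \qed

\section{Proof of Proposition~\ref{dense}}

\subsection{} The group $G$ is split again. Put $\cG=G(F)^{d+1}$. Suppose that a non-zero element $\zeta\in\bigotimes_i\mathfrak{Z}_{\Omega_i}$ vanishes at all the tuples in question. We regard $\zeta$ as an element of the Bernstein center of $\cG$ that is zero on the other components, and let it act on functions through right translation.

Let $f_1\in C_c^\infty(\cG)$ belong to the component $\prod\Omega_i$, and put $f_S=\zeta f_1$. This function is invariant under the diagonal subgroup $Z(k)$. Given $K$ and $S=\{v_0,\dots,v_d\}$, let $f$ be the product of $f_S$ and the characteristic function of $\prod_{u\notin S}G(\mathcal{O}_u)$. Form ${\rm P}f$ as in Lemma~\ref{kuz}, with $Z'$ trivial. For each $x$ we have ${\rm P}f(x,\cdot)=\zeta\phi$, where $\phi$ is the analogous series for $f_1$. The function $\phi$ is compactly supported on $G(K)\backslash G(\A)$, and it is cuspidal because $\Omega_0$ is supercuspidal.

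Let $\Lambda\subset Z(K_{v_0})$ be as in \S~5. For each unitary character $\chi$ of $\Lambda$, the function $\sum_{a\in\Lambda}\chi(a)^{-1}\phi(a\,\cdot)$ lies in a finite sum of cuspidal representations that are unramified outside $S$. By our supposition, $\zeta$ kills it. Fourier inversion on $\Lambda$ gives ${\rm P}f=0$. In the generic case, $\zeta$ kills the globally generic summands, and the same argument shows that all Whittaker coefficients of ${\rm P}f(x,\cdot)$ vanish. We now contradict each of these conclusions.

There are curves over $k$ with arbitrarily many rational points. Their gonality tends to infinity, since the number of rational points is at most $q+1$ times the gonality. Their genus tends to infinity as well. We let $K$ run through the function fields of such a sequence of curves.

\subsection{} In the first case, we can choose $f_1$ so that $f_S(1)\neq0$, because $\zeta\neq0$ commutes with translations. Let $J$ be an open subgroup fixing $f_S$ on the right.

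The groups $\Gamma=G(\mathcal{O}_S)$ satisfy the hypotheses of Lemma~\ref{bs}. Their images in $(G/Z)(F)^{d+1}$ are discrete, and they have finite covolume modulo the center by reduction theory. To check $(*)$, fix a faithful representation of $G$ over $k$. If $\gamma$ has a conjugate in a given compact set, its characteristic polynomial has coefficients of bounded degree. In large gonality they are constant, and this bounds the order of $\gamma$.

The torsion subgroup of $Z(\mathcal{O}_S)$ is $Z(k)$. In large gonality, the lemma therefore gives $x\in\cG$ with $\Gamma^x\cap{\rm supp}\,f_S\subset Z(k)J$. Then ${\rm P}f(x,x)$ is a positive multiple of $f_S(1)$, a contradiction.

\subsection{} In the generic case, arrange in \S~\ref{setup} that the restriction $\theta_S$ of $\theta^\tau$ to $N(F)^{d+1}$ does not depend on $K$. The unitary points are Zariski dense in each $\Omega_i$, so $\zeta$ is non-zero on some unitary generic representation of $\cG$. Such a representation is a quotient of the representation compactly induced from $\theta_S$. The latter is in turn a quotient of $C_c^\infty(\cG)$, by integration against $\overline{\theta}_S$. So we can choose $f_1$ such that
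\begin{equation*}
\int_{N(F)^{d+1}}f_S(n)\overline{\theta_S(n)}\,dn\neq0.
\end{equation*}
For large genus, \eqref{small} holds. The elements $z\in Z(K)$ that contribute in Lemma~\ref{kuz} lie in $Z(\mathcal{O}_S)$ and in a fixed compact subset of $\cG$. In large gonality they therefore lie in $Z(k)$. The double integral in the lemma is then a positive multiple of the integral above, a contradiction. \qed

\end{document}
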